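# Finite time blow-up for the Dirac–Klein–Gordon system in four and more space dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth compactly supported data of arbitrarily small charge for which the solution of the Dirac–Klein–Gordon equations becomes singular in finite time. The space dimension is any $d\ge5$, or $d=4$ with eight-component spinors, and one of the two masses is assumed to vanish. Thus conservation of charge, which yields global solutions for $d\le2$, fails to do so above the critical dimension $d=3$. The proof uses an infinite sequence of focusing chiral beams, each amplified by its predecessor, and two-phase geometric optics with exponentially small errors.

## 0 Introduction

We consider the Dirac–Klein–Gordon equations in $d$ space dimensions,
$$-i\partial_t\psi-i\alpha\cdot\nabla\psi+M\beta\psi=g\phi\beta\psi, \tag{0.1}$$
$$\partial_t^2\phi-\Delta\phi+m^2\phi=\langle\beta\psi,\psi\rangle, \tag{0.2}$$
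with data
$$\psi(0)=\psi_0,\qquad \phi(0)=\phi_0,\qquad \partial_t\phi(0)=\phi_1. \tag{0.3}$$
The spinor $\psi$ has values in $\mathbf C^N$ and $\phi$ is real. The matrices $\alpha_1,\dots,\alpha_d,\beta$ are hermitian, anticommute, and have square $I$. The constants $M,m,g$ are real, and $g\ne0$.

The energy of this system has no sign. The basic question for large data is therefore whether the conserved charge $\|\psi\|_{L^2}^2$ prevents singularities. For $d=1$ it does, as was shown by Chadam [Ch]. Pecher [P] obtained global solutions from charge conservation for $\psi_0\in L^2$ and $(\phi_0,\phi_1)\in H^k\times H^{k-1}$, $0<k<\frac12$. The local theory was later completed in [MNT], and global solutions below $L^2$ were found in [Se], [Te], [Ca]. For $d=2$ global existence is due to Grünrock and Pecher [GP].

For $d=3$ the charge is scale invariant. Almost critical local solutions [AFS] and small global solutions [BH], [W] are known, and the large data problem is open (see the account in [Bo]). For $d\ge4$ the charge is supercritical. Small data in $d=4$ are treated in [Za]. We know of no earlier example, in any dimension, of a smooth solution of (0.1), (0.2) which breaks down.

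We show that for $d\ge4$ there are data in $C_0^\infty$, of arbitrarily small charge, whose solution blows up in finite time (Theorem 3.1). We make two assumptions:

- **(A1)** $mM=0$.
- **(A2)** There is a hermitian matrix $\alpha_5$ with $\alpha_5^2=I$ which anticommutes with $\alpha_1,\dots,\alpha_4,\beta$.

Assumption (A2) is automatic for $d\ge5$. For $d=4$ it holds for the parity invariant system with $N=8$, but not for $N=4$. The cases $mM\neq0$, $(d,N)=(4,4)$ and $d=3$ are not settled here.

The mechanism is as follows. A free massless spinor of one chirality satisfies $\langle\beta\psi,\psi\rangle=0$, so together with $\phi=0$ it is an exact solution, however large. When two oscillating beams of opposite chirality cross, the first amplifies the second exponentially if it is suitably polarized. The second leaves with a polarization of the same kind, focuses, and amplifies a third, and so on. The gain exceeds every power of the frequency, so infinitely many beams can be hidden in smooth data. A parity rule for the harmonics ensures that a crossing emits nothing else, up to exponentially small errors.

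The idea of letting each scale amplify the next comes from fluid mechanics. It is due to Córdoba and Martínez-Zoroa [CM], and it underlies the recent unforced Euler singularities of OpenAI (see [D]) and of [ABC], [Ze], which also use approximations of high finite order. Tao [Ta] used a cascade of focusing waves for wave systems with a specially designed nonlinearity. Blow-up for supercritical defocusing wave equations was obtained by a different method in [SWZ]. Solutions with vanishing source go back to Chadam and Glassey [CG]. We use the profile formalism of geometric optics [JMR], and we correct the approximate solution backwards from the singular time, as in [Me]. No theorem from these papers is needed.

Section 1 contains the algebra and the geometry of the beams. In Section 2 we analyze one crossing and summarize the outcome in Proposition 2.1. Section 3 assembles the crossings and passes to an exact solution.

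The construction depends on two small numbers. We first fix $\delta>0$, and then $\ell_0>0$ depending on $\delta$ and $m$. The constants $c,C>0$ are independent of $\delta$, $\ell_0$ and the number $k$ of the beam. Constants $C_p$ may depend on $\delta$, $m$ and an order of differentiation $p$. The symbol $o(1)$ refers to $\ell_0\to0$, uniformly in $k$.

## 1 Preliminaries

The matrices $\alpha_1,\dots,\alpha_5,\beta$ generate a copy of $M_8(\mathbf C)$, so they have an invariant subspace of dimension eight. We look for solutions with values in this subspace which depend only on $t$ and $x\in\mathbf R^4$.

We regard the subspace as a real euclidean space $\mathcal V$, and from now on $\langle\cdot,\cdot\rangle$ is its real scalar product. Multiplication by the imaginary unit of $\mathcal V$ is written $J$. The letter $i$ is kept for Fourier series and complexifications. Put
$$D=\partial_t+\alpha\cdot\nabla,\qquad D'=\partial_t-\alpha\cdot\nabla,\qquad DD'=\Box=\partial_t^2-\Delta .$$
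We replace $\phi$ by $M-g\phi$ and $\psi$ by $|g|^{1/2}\psi$. By (A1) the system becomes
$$D\psi=-\phi J\beta\psi,\qquad(\Box+m^2)\phi=\varsigma\langle\beta\psi,\psi\rangle,\qquad\varsigma=-\operatorname{sign}g. \tag{1.1}$$

The hermitian involution $\Gamma=\alpha_1\cdots\alpha_5$ commutes with the $\alpha_j$ and anticommutes with $\beta$. Let $\mathcal V_k=\ker(\Gamma-(-1)^k)$. Then $D$ and $D'$ preserve $\mathcal V_k$, while $\beta\mathcal V_k=\mathcal V_{k+1}$. In particular $\langle\beta\psi,\psi\rangle=0$ on $\mathcal V_k$.

For a unit vector $n\in\mathbf R^4$ let $P(n)=\frac12(I+\alpha\cdot n)$. Since $\alpha_5$ exchanges $P(n)\mathcal V_k$ and $P(-n)\mathcal V_k$, both have complex dimension two. From $\beta P(n')\beta=P(-n')$ and $P(n)(\alpha\cdot n')P(n)=(n\cdot n')P(n)$ we get
$$P(n')\beta=\Big(\frac{1-n\cdot n'}2\Big)^{1/2}T\quad\text{on }P(n)\mathcal V_k, \tag{1.2}$$
where $T$ is an isometry onto $P(n')\mathcal V_{k+1}$ commuting with $J$.

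Let $E$ be one of these spaces and $E^c\cong\mathbf C^4$ its complexification. Then $H=iJ$ is a hermitian involution of $E^c$. We call a complex two-dimensional subspace $U\subset E^c$ *neutral* if $(Hv,v)=0$ for all $v\in U$. With $\Pi_U$ the orthogonal projection, put $\Theta_U=\Pi_U-\overline{\Pi_U}$.

**Lemma 1.1.** *Let $U$ be neutral and $\Theta_U\ne0$. Then $J\Theta_U/\|\Theta_U\|$ is a hermitian involution. Its eigenspaces $U_\pm$ are neutral, and $\|\Theta_{U_\pm}\|=1$. Neutral planes with $\|\Theta_U\|=1$ exist.*

**Proof.** Neutrality means $HU=U^\perp$, that is, $H\Pi_UH=I-\Pi_U$. The same identity holds for $\overline{\Pi_U}$, so $\Theta_U$ anticommutes with $J$. Thus $i\Theta_U$ is a real antisymmetric map of $E\cong\mathbf C^2$ which is antilinear. Every such map is a multiple of $(v_1,v_2)\mapsto(-\bar v_2,\bar v_1)$, so $\Theta_U^2=\|\Theta_U\|^2I$.

Hence $J\Theta_U/\|\Theta_U\|$ is a hermitian involution. It anticommutes with $H$ and changes sign under complex conjugation. Therefore $HU_+=\overline{U_+}=U_-=U_+^\perp$, which gives the claims on $U_\pm$. The argument applies to any nonzero antisymmetric antilinear map in place of $i\Theta_U$, and this proves existence. ∎

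We measure profiles $f(X,\theta)=\sum_{\mu\in\mathbf Z^2}f_\mu(X)e^{i\mu\cdot\theta}$, $X\in\mathbf R^5$, by the pointwise Gevrey norms
$$|f|_\sigma(X)=\sum_\mu e^{|\mu_1|+|\mu_2|}\sum_{l\ge0}\frac{\sigma^l}{(l!)^{9/8}}|\nabla^lf_\mu(X)|,\qquad0<\sigma\le1 .$$
Here $|\nabla^lf|$ is the largest modulus of a derivative of order $l$. Functions of one angle, or of none, are included. The formulas of Leibniz and Faà di Bruno give the following standard rules.

- **(G1)** $|ff'|_\sigma\le C|f|_\sigma|f'|_\sigma$.
- **(G2)** $|\partial_Xf|_{(1-\vartheta)\sigma}\le C\sigma^{-1}\vartheta^{-9/8}|f|_\sigma$ for $0<\vartheta<1$.
- **(G3)** If $|\nabla^l\Phi|\le C^ll!$ for $l\ge1$, then $|f\circ\Phi|_{\sigma/C'}\le C'|f|_\sigma\circ\Phi$, with $C'$ depending only on $C$.

Next we fix the scales. Let $\ell_{k+1}=\ell_k^{1+\delta}$ and
$$\omega_k=\ell_k^{-5/4},\quad h_k=\ell_k^{1/4},\quad\nu_k=\ell_k^\delta,\quad\varepsilon_k=\ell_k^{\delta^2},\quad G_k=(\log\ell_k)^2,$$
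$$\sigma_k=\varepsilon_k^{1/10},\quad\sigma_k'=\sigma_k^{1-\delta/2},\quad\Lambda_k=\sigma_k^{-1/2},\quad q_k^2=\frac{G_k\,\omega_{k+1}}{\omega_k\,\ell_{k+1}}.$$
Note that $\ell_{k+1}=\nu_k\ell_k$ and $\nu_{k+1}=\varepsilon_k\nu_k$. Beam $k$ will have frequency $\omega_k$ and aperture $\nu_k$, and it will meet beam $k+1$ at time $-\ell_k$.

Its direction $n_k$ is the unit vector in the $(x_1,x_2)$-plane with polar angle $k\pi/2+2^{-k}/10$. Thus $0<n_k\cdot n_{k+1}\le\frac1{20}$. Put $P_k=P(n_k)$ and $E_k=P_k\mathcal V_k$. The axis of the beam is
$$\mathbf x_k(t)=(t+\ell_k)n_k-\sum_{j>k}(\ell_{j-1}-\ell_j)n_j .$$
With $x'=x-\mathbf x_k(0)$, and $x'_\perp\in\mathbf R^3$ its component orthogonal to $n_k$, define
$$r_k=-\tfrac12(t+n_k\cdot x'),\qquad y_k=x'_\perp/r_k,\qquad s_k=t-n_k\cdot x'+\tfrac12r_k|y_k|^2 .$$
Write $\partial f\cdot\partial f'=f_tf'_t-\nabla f\cdot\nabla f'$. Dropping the index and using the coordinates $z=1/r$, $s$, $y$, one computes
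$$\partial s\cdot\partial=z^2\partial_z,\qquad\Box(r^{-3/2}a)=r^{-7/2}(2\partial_z\partial_s-\Delta_y)a. \tag{1.3}$$
So $s$ is a null phase, and its rays are the lines on which $s$ and $y$ are constant. Moreover
$$B_k:=\partial_ts_k-\alpha\cdot\nabla s_k=2P_k+O(|y_k|).$$
Finally let
$$X_k=\big(\nu_k^{-1}\log(\ell_k/r_k),\ \Sigma_k,\ Y_k\big),\qquad\Sigma_k=s_k/\ell_{k+1},\qquad Y_k=y_k/\nu_k,$$
and define the tube $\mathcal T_k=\{r_k>0,\ |(\Sigma_k,Y_k)|\le1,\ t\le-\ell_k/2\}$.

**Lemma 1.2.** *There is a constant $C_0$ with the following properties.*

*(a) $\mathcal T_j\cap\mathcal T_k=\emptyset$ if $|j-k|\ge2$.*

*(b) $|t+\ell_k|<C_0\ell_{k+1}$ on $\mathcal T_k\cap\mathcal T_{k+1}$.*

*(c) $t<-\ell_k+C_0\ell_{k+1}$ on $\mathcal T_k\cap\{|x|\le-t\}$.*

**Proof.** On $\mathcal T_k$ we have $r_k=|t|(1+O(\nu_k))$ and $|x-\mathbf x_k(t)|\le C\nu_k|t|$. For $j\ge k+2$,
$$\mathbf x_k(t)-\mathbf x_j(t)=|t|(n_j-n_k)-\ell_k(n_{k+1}-n_k)+O(\ell_{k+1}).$$
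The distance from $n_j$ to the line through $n_k$ and $n_{k+1}$ is $\frac12|n_j-n_k||n_j-n_{k+1}|\ge c2^{-k}$. Since $2^k\nu_k=o(1)$, (a) follows.

Part (b) follows from $\mathbf x_{k+1}(t)-\mathbf x_k(t)=(t+\ell_k)(n_{k+1}-n_k)$.

If $(t,x)\in\mathcal T_k$ and $t+\ell_k\ge C_0\ell_{k+1}$, then
$$-n_{k+1}\cdot x\ge\ell_k-\tfrac1{20}(t+\ell_k)-C\ell_{k+1}>-t,$$
which gives (c). ∎

## 2 The crossing of two beams

Fix $\eta\in C_0^\infty(\mathbf R^4)$, supported in the unit ball, with $\eta\ge0$, $\eta(0)=1$, and $|\eta|_\sigma$ bounded for some $\sigma>0$.

**Definition 2.1.** Let $a_k(X_k,\theta)$, $\theta\in\mathbf R/2\pi\mathbf Z$, have values in $\mathcal V_k$, only odd harmonics, and support in $|(\Sigma_k,Y_k)|\le1$. It is *admissible* if there is a neutral plane $U_k\subset E_k^c$ with $\|\Theta_{U_k}\|\ge\frac12$ and an orthonormal basis $\xi_k,\xi_k'$ of $U_k$ such that, with
$$f_k=\eta(\Sigma_k,Y_k)\operatorname{Re}\big[(\xi_k\cos\Lambda_k\Sigma_k+\xi_k'\sin\Lambda_k\Sigma_k)e^{i\theta}\big], \tag{2.1}$$
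one has
$$|\partial_\theta a_k|_{\sigma_k'}\le G_k^2,\qquad|\partial_\theta(P_ka_k-f_k)|_{\sigma_k'}\le\varepsilon_k^{1/3}\qquad\text{for }|\log(r_k/\ell_k)|\le1 .$$
The corresponding beam is $D'\chi_k$, where
$$\chi_k=q_k(\ell_k/r_k)^{3/2}a_k(X_k,\omega_ks_k).$$

Since $\Lambda_k\sigma_k'\le1$, we have $|\partial_\theta f_k|_{\sigma_k'}\le C$. In particular $f_k$ itself is admissible.

Let an admissible $a_k$ be given. We want to construct $a_{k+1}$. We call beam $k$ the *pump* and beam $k+1$ the *signal*. Until Proposition 2.1 their quantities $r,s,y,P,B$ carry the indices 1 and 2, and we omit the index $k$ from $\ell,h,\nu,\varepsilon,\sigma,\sigma',G,\Lambda$.

We write $\psi=D'\chi$ and take $\ell$ as the unit of length. This multiplies $\chi$ by $\ell^{1/2}$, and $\phi$ and $m$ by $\ell$. The frequencies and amplitudes become
$$N_1=h^{-1},\qquad N_2=h^{-1}\nu^{-5/4},\qquad Q_1=\ell^{1/2}q_k,\qquad Q_2=\ell^{1/2}\nu^{3/2}q_{k+1}.$$
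They satisfy
$$\nu\frac{N_1}{N_2}Q_1^2=G,\qquad\varepsilon\nu^2\frac{N_2}{N_1}Q_2^2=G_{k+1}\nu^{1/2-5\delta/4}. \tag{2.2}$$
The first number measures the action of the pump on the signal, and the second the reverse action. The numbers $\nu,\varepsilon,\sigma,G,Q_j,hN_j$ and their inverses are all at most $h^{-C\delta}$.

With $z=1/r_2$ we use the coordinates
$$X=(Z,\Sigma,Y)=\Big(\frac1\nu\log\frac{1+z}2,\ \frac{s_2}{\varepsilon\nu^2},\ \frac{y_2}{\varepsilon\nu}\Big),\qquad Z_-\le Z\le Z_+ .$$
Here $Z_-=-1/\nu$, and $Z_+$ corresponds to $z=3/\nu$. This range includes some negative $z$, which is only a technical convenience. Note that $(\Sigma,Y)=(\Sigma_{k+1},Y_{k+1})$ and that the two axes cross at $X=0$.

Along the axis of the pump we have $r_2=1-\frac12(1+n_k\cdot n_{k+1})(t+1)$. So we may fix $C_1$ such that the part of $\mathcal T_k$ with $|t+1|\le2C_0\nu$ lies in $|Z|\le C_1-1$. Let $\Omega=\mathcal T_k\cap\{|Z|\le C_1\}$.

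On $\Omega$ the variable $\hat X=(Z,\varepsilon\nu\Sigma,\varepsilon Y)$ is bounded. The functions $r_j$, $B_j$, $\nu X_k$ and $\kappa=\partial s_1\cdot\partial s_2$ are analytic in $\nu\hat X$, with uniform bounds. At $X=0$ they equal $1$, $2P_j$, $0$ and $\kappa_0=1-n_k\cdot n_{k+1}$. By (G3), the bounds of Definition 2.1 hold, up to a constant factor, in the variables $\hat X$ with radius $\sigma'/C$.

The rays of the pump are the integral curves of
$$V=\varepsilon\nu^2\kappa^{-1}\,\partial s_1\cdot\partial=\partial_\Sigma+\varepsilon\nu\,v_0\partial_Z+\nu\,v\cdot\partial_Y, \tag{2.3}$$
where $v_0\ge c$ and $v_0,v$ are again analytic in $\nu\hat X$.

We look for profiles depending on $X$ and on two angles, to be evaluated at $\theta_j=N_js_j$. Write
$$\partial_j=\partial_{\theta_j},\qquad L_j=\partial s_j\cdot\partial+\tfrac12\Box s_j,\qquad\mathcal L=\Box+2N_1L_1\partial_1+2N_2L_2\partial_2 .$$
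Then (1.1) follows from
$$\begin{aligned}
\psi&=(D'+N_1B_1\partial_1+N_2B_2\partial_2)\chi,\\
(\mathcal L+2\kappa N_1N_2\partial_1\partial_2)\chi&=-\phi J\beta\psi,\\
(\mathcal L+2\kappa N_1N_2\partial_1\partial_2+m^2\ell^2)\phi&=\varsigma\langle\beta\psi,\psi\rangle .
\end{aligned} \tag{2.4}$$

Since $\beta$ exchanges the chiralities, these equations are compatible with the following **parity rule**:

> The $\mathcal V_k$-part of $\chi$ has only harmonics $(\mu_1,\mu_2)$ of type (odd, even). The $\mathcal V_{k+1}$-part has only type (even, odd). The field $\phi$ has only type (odd, odd).

Thus $\partial_1\partial_2$ is invertible on $\phi$. On $\chi$ it annihilates only the harmonics (odd, 0) and (0, odd), and each of these has a single chirality. Let $\Pi_1,\Pi_2$ be the projections onto these two families, and $\Pi_3=I-\Pi_1-\Pi_2$. We set $\chi=\chi^1+\chi^2+\chi^3$ accordingly, with
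$$\chi^1=Q_1r_1^{-3/2}(a_k+b),\qquad\chi^2=Q_2r_2^{-3/2}a .$$
The leading parts of $\psi$ and $\phi$ are
$$\psi^j=N_jB_j\partial_j\chi^j\quad(j=1,2),\qquad\phi^0=\varsigma\kappa^{-1}\langle\beta B_1\chi^1,B_2\chi^2\rangle .$$
By (1.3), the $\Pi_2$-part of the equation for $\chi$ reads
$$\partial_2\partial_Za=-\frac{\nu(1+z)r_2^{7/2}}{2N_2Q_2}\Pi_2(\phi J\beta\psi)+\frac{\nu(1+z)\Delta_{y_2}a-2\partial_{s_2}\partial_Za}{2N_2}. \tag{2.5}$$

In the first term on the right, replace $\phi,\psi$ by $\phi^0,\psi^1$ and put $b=0$. Freeze the coefficients at $X=0$, and evaluate $a_k$ on the axis of the signal. By (2.2) the term becomes $K(Z)a$, where
$$K(Z)v=-\frac{8\varsigma G}{\kappa_0}\,\frac1{2\pi}\int_0^{2\pi}\langle\beta\mathbf a,P_2v\rangle\,J\beta\,\partial_1\mathbf a\,d\theta_1,\qquad\mathbf a=P_1a_k\big|_{X=(Z,0,0)}. \tag{2.6}$$
The matrix $K$ vanishes for $|Z|\ge C_1-1$, and $|K|_{\sigma'/C}\le CG$.

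**Lemma 2.1.** *There is a nondecreasing function $\gamma(Z)$, equal to $0$ for $Z\le-C_1$ and to a constant $\gamma_\infty\ge cG$ for $Z\ge C_1$, such that the following holds with $W=e^{\gamma-\gamma_\infty}$.*

*(a) On each odd harmonic, the propagator of $\partial_Zv=K\partial_2^{-1}v$ from $Z'$ to $Z\ge Z'$ has norm at most $CG\,W(Z)/W(Z')$.*

*(b) There are a neutral plane $U_{k+1}\subset E_{k+1}^c$ with $\|\Theta_{U_{k+1}}\|\ge\frac12$, an orthonormal basis of it, and a solution $a^0$ of this equation such that $P_2a^0=f_{k+1}$ for $Z\ge C_1$. For $Z\le-C_1$, $a^0$ has the form of $f_{k+1}$ with the basis replaced by two vectors of length at most $Ce^{-\gamma_\infty}$.*

**Proof.** Since $K=KP_2$, the component in $E_{k+1}$ solves a closed equation. By (1.2), on $E_{k+1}$ we have
$$P_2K=-4\varsigma GJA,\qquad Av=\frac1{2\pi}\int_0^{2\pi}\langle T\mathbf a,v\rangle\,T\partial_1\mathbf a\,d\theta_1 .$$
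The matrix $A$ is real and antisymmetric. If $T\mathbf a=\operatorname{Re}(\xi e^{i\theta_1})$, then $A=\frac i4(\xi\xi^*-\overline{\xi\xi^*})$.

Insert $\mathbf a=f_k+O(\varepsilon^{1/3})$ and put $\Theta=\Theta_{TU_k}$. Then $A=\frac i8\eta^2\Theta$, up to an error $O(\varepsilon^{1/3})$ and bounded constant matrices multiplied by $\eta^2\cos2\Lambda\Sigma_k$ or $\eta^2\sin2\Lambda\Sigma_k$. On the axis of the signal $d\Sigma_k/dZ=2\kappa_0+O(\nu)$, so these two functions have primitives $O(\Lambda^{-1})$.

On the harmonic $e^{in\theta_2}$ the equation is therefore
$$v'=\frac1n(\gamma'S+R)v,\qquad S=-\varsigma\frac{J\Theta}{\|\Theta\|},\qquad\gamma'=\tfrac12G\|\Theta\|\eta^2 .$$
Here $\int|R|\,dZ\le CG$, and the primitive $R_1=\int_{-\infty}^ZR$ satisfies $|R_1|\le CG(\Lambda^{-1}+\varepsilon^{1/3})$. Since $\eta(0)=1$ and $\|\Theta\|\ge\frac12$, we have $cG\le\gamma_\infty\le CG$.

The substitution $v=(I+R_1/n)\tilde v$ gives
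$$\tilde v'=(\gamma'S/n+\tilde R)\tilde v,\qquad\int|\tilde R|\,dZ\le CG^2(\Lambda^{-1}+\varepsilon^{1/3})=o(1).$$
By Lemma 1.1, $S$ is a hermitian involution. Hence the propagator on $E_{k+1}^c$ has norm at most $2W(Z)/W(Z')$. The component $(I-P_2)v$ is obtained by one integration, which costs the factor $\int|K|\le CG$. This proves (a).

Let $U_+=\ker(S-I)$. For $n=1$, Duhamel's formula shows that the propagator from $-C_1$ to $C_1$ is
$$\mathcal U=e^{\gamma_\infty}(\Pi_{U_+}+o(1)).$$
Its generator is a real multiple of $HA$. As $A$ is antihermitian, $\mathcal U$ preserves $(Hv,v)$ exactly. Therefore $U_{k+1}=\mathcal UU_+$ is neutral. It is close to $U_+$, so $\|\Theta_{U_{k+1}}\|=1+o(1)$.

Choose an orthonormal basis of $U_{k+1}$. Its preimages under $\mathcal U$ have length at most $2e^{-\gamma_\infty}$. Taking them as the vectors in $a^0$ for $Z\le-C_1$ gives (b). ∎

The unknowns are now $u=(u_1,u_2,u_3,u_4)$, defined by
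$$b=\nu^{1/6}\partial_1^{-1}u_1,\qquad a=a^0+\partial_2^{-1}u_2,\qquad\chi^3=h^{1/2}\partial_1^{-1}\partial_2^{-1}u_3,\qquad\phi=\phi^0+h^{1/32}u_4 .$$
They are real and obey the parity rule. The function $u_1$ is defined for $|Z|\le C_1$ and supported in $\Omega$. The function $u_2$ is supported in $|(\Sigma,Y)|\le1$. The functions $u_3,u_4$ are supported in $\mathcal T_k\cap\mathcal T_{k+1}$, and so are all nonlinear terms.

Let $\zeta(Z)$ be a cut-off with $|\zeta|_c\le C$ which vanishes near $Z_-$ and equals 1 for $Z\ge Z_-+1$, hence for $z\ge0$. We consider
$$Vu_1=F_1,\qquad(\partial_Z-K\partial_2^{-1})u_2=F_2,\qquad u_3=F_3,\qquad u_4=F_4, \tag{2.7}$$
where
$$\begin{aligned}
F_1&=-\frac{\varepsilon\nu^2r_1^{3/2}}{2\kappa N_1Q_1\nu^{1/6}}\Big[\Pi_1(\phi J\beta\psi)+Q_1\Box(r_1^{-3/2}b)\Big],\\
F_2&=-\frac{\nu(1+z)r_2^{7/2}}{2N_2Q_2}\Pi_2(\phi J\beta\psi)-Ka+\zeta\,\frac{\nu(1+z)\Delta_{y_2}a-2\partial_{s_2}\partial_Za}{2N_2},\\
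F_3&=-\frac{\Pi_3(\phi J\beta\psi)+\mathcal L\chi^3}{2\kappa N_1N_2h^{1/2}},\\
F_4&=\frac{\partial_1^{-1}\partial_2^{-1}\big[\varsigma\langle\beta\psi,\psi\rangle-2\varsigma\langle\beta\psi^1,\psi^2\rangle-(\mathcal L+m^2\ell^2)\phi\big]}{2\kappa N_1N_2h^{1/32}} .
\end{aligned}$$
For $z>0$ this is the system (2.4) with the term $\mathcal L(Q_1r_1^{-3/2}a_k)$ left out. That term is the defect $\Box\chi_k$ of the pump, and it belongs to the preceding step.

We use a radius which decreases during the crossing. For $1\le\lambda\le2$ let $[f]_\lambda(X)$ be the norm $|f|_{\bar\sigma}(X)$ with
$$\bar\sigma=\lambda\sigma\exp(-Z^\flat/C_1),\qquad Z^\flat=\max(-C_1,\min(Z,C_1)).$$

**Lemma 2.2.** *(a) If $(\partial_Z-K\partial_2^{-1})u=F$ and $u$ has only harmonics (0, odd), then for fixed $\Sigma,Y$*
$$\frac{[u]_\lambda}W(Z)\le CG\Big(\frac{[u]_\lambda}W(Z_-)+\int_{Z_-}^Z\frac{[F]_\lambda}W\,dZ'\Big).$$

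*(b) If $Vu=F$ on $\Omega$ and $u$ vanishes near $Z=-C_1$, then $[u]_\lambda\le\int[F]_\lambda\,d\Sigma$. The integral is taken along the ray up to the point considered.*

**Proof.** The estimates below are first applied to partial sums over $l$, so that all quantities are finite.

(a) Differentiate the equation, apply Lemma 2.1(a) to each derivative, and sum, using that $\bar\sigma$ is nonincreasing. The commutators with $K$ add to $[F]_\lambda$ a term supported in $|Z|\le C_1$ and bounded by
$$C\frac\sigma{\sigma'}|K|_{\sigma'/C}[u]_\lambda\le CG\sigma^{\delta/2}[u]_\lambda .$$
Since $G^2\sigma^{\delta/2}=o(1)$, Gronwall's lemma absorbs it.

(b) By (2.3), the derivatives of order $j\ge1$ of the coefficients of $V$ are bounded by $\nu^2C^jj!$. For $l'=l-j+1$ we have
$$\frac{\bar\sigma^l}{(l!)^{9/8}}\binom lj j!\le\bar\sigma^{j-1}\,l'\,\frac{\bar\sigma^{l'}}{(l'!)^{9/8}} .$$
Summing the commutators, we obtain along a ray
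$$V[u]_\lambda\le[F]_\lambda+(C\nu^2+V\log\bar\sigma)\sum_{\mu,l}e^{|\mu_1|+|\mu_2|}\frac{l\,\bar\sigma^l}{(l!)^{9/8}}|\nabla^lu_\mu| .$$
Here $V\log\bar\sigma\le-c\varepsilon\nu$ and $\nu/\varepsilon=o(1)$. So the last term is nonpositive. ∎

Part (a) gives $[a^0]_2+[\partial_2a^0]_2\le CGW$, because $\Lambda_{k+1}\sigma\le1$.

Let $\mathcal Nu$ be obtained by inserting $u$ into the right sides of (2.7) and solving, with zero data for the two transport equations. The map $\mathcal N$ preserves the parity rule and the supports.

Let $\tau(Z)$ be affine with $\tau(Z_-)=0$ and $\tau(Z_+)=\frac12$. Splitting $u$ according to the parity of $\mu_2$, put
$$\|u\|_{\lambda,j}=\sup_Xe^{-j\tau(Z)}\big([u_{\rm even}]_\lambda+W^{-1}[u_{\rm odd}]_\lambda\big),\qquad I_*=\lceil h^{-3/4}\rceil .$$

**Lemma 2.3.** *Let $1\le\lambda'<\lambda\le2$ with $\lambda-\lambda'\ge1/(8I_*)$, and let $j\ge0$. Put*
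$$\mathcal E_j=\varepsilon^{4/5}+\frac{h^{1-C\delta}}{(j+1)(\lambda-\lambda')^{9/4}} .$$
*Then $\|\mathcal N0\|_{\lambda',0}\le\mathcal E_0$. If $\|u\|_{\lambda,0},\|u'\|_{\lambda,0}\le1$, then*
$$\|\mathcal Nu-\mathcal Nu'\|_{\lambda',j}\le\mathcal E_j\|u-u'\|_{\lambda,j}.$$

**Proof.** We call an expression $O(\rho)$ if, on the unit ball of $\|\cdot\|_{\lambda,0}$, two bounds hold. It is at most $C\rho$ in $\|\cdot\|_{\lambda',0}$, and its Lipschitz constant from $\|\cdot\|_{\lambda,j}$ to $\|\cdot\|_{\lambda',j}$ is at most $C\rho$.

Every product which is odd in $\mu_2$ contains an odd factor, and $W\le1$. Hence (G1) respects the weights. The multipliers $\partial_1^{-1},\partial_2^{-1}$ are bounded, and every $\partial_1$ or $\partial_2$ acting on an unknown is cancelled by one of them.

By (G2), a derivative in $(t,x)$ costs at most
$$h^{-C\delta}(\lambda-\lambda')^{-9/8}\le h^{-27/32-C\delta}.$$
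For two derivatives we split the loss of radius in halves. It follows that $\phi$, $\phi^0$, $h\psi^1$, $h\psi^2$ are $O(h^{-C\delta})$, and
$$h(\psi-\psi^1-\psi^2)=O(h^{5/32-C\delta}),\qquad\phi-\phi^0=O(h^{1/32-C\delta}). \tag{2.8}$$

**A. The algebraic equations.** In $F_3$ the nonlinear term is $O(h^{1/2-C\delta})$. In the term $\mathcal L\chi^3/(N_1N_2)$ each derivative is accompanied by a factor $h$. So $F_3=O(h^{5/32-C\delta})$.

By chirality, $\langle\beta(\psi^1+\psi^2),\psi^1+\psi^2\rangle=2\langle\beta\psi^1,\psi^2\rangle$. Using (2.8) we get $F_4=O(h^{1/8-C\delta})$.

**B. The nonlinear terms of the transport equations.** By (2.8) we may replace $\phi J\beta\psi$ by $\phi^0J\beta\psi^2$ in $F_1$, and by $\phi^0J\beta\psi^1$ in $F_2$. The error is $O(h^{1/32-C\delta})$.

By (2.2), the resulting term in $F_1$ is $O(G^C\nu^{1/3-5\delta/4})$.

In $F_2$ the resulting term differs from $Ka$ for three reasons.

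- The terms containing $b$ are $O(G^C\nu^{1/6})$.
- The variation of $r_j,B_j,\kappa$ contributes $O(G^C\nu)$.
- The pump is evaluated at $X$ instead of $(Z,0,0)$.

For the third contribution, recall that $a_k$ has radius $\sigma'/C$ in $\hat X=(Z,\varepsilon\nu\Sigma,\varepsilon Y)$. Every derivative in $\Sigma$ or $Y$ therefore yields a factor $\varepsilon$. For pure $Z$-derivatives the mean value theorem and (G2) yield a factor $C\varepsilon/\sigma'$, since $|(\Sigma,Y)|\le1$. This contribution is thus $O(G^C\varepsilon^{9/10})$.

All terms in B are supported in $|\Sigma|\le1$, $|Z|\le C_1$. So in Lemma 2.2 they are integrated over intervals of bounded length, along which $\tau$ increases. For small $\delta$ and $\ell_0$, parts A and B together contribute at most $\varepsilon^{4/5}$.

**C. The linear second order terms.** The remaining terms of $F_1$ and $F_2$ have norm at most $h^{1-C\delta}(\lambda-\lambda')^{-9/4}$. Both $\partial_Z\tau$ and $V\tau$ are at least $h^{C\delta}$. Hence the integral of $e^{j\tau}$ along either family of rays is at most $h^{-C\delta}e^{j\tau}/(j+1)$. Lemma 2.2 now gives the second term of $\mathcal E_j$. ∎

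We return to the original unit of length and collect the result.

**Proposition 2.1.** *Let $a_k$ be admissible. There are an admissible $a_{k+1}$ defined on all of $\mathcal T_{k+1}$, a smooth spinor $\tilde\chi_k$ defined for $t\le-\ell_k+2C_0\ell_{k+1}$, and a smooth real function $\phi_k$, with the following properties for $t\ge-1$ and all $p\ge0$.*

*(a) The spinor $\tilde\chi_k$ is supported in $\mathcal T_k\cap\{t\ge-\ell_k-C_0\ell_{k+1}\}$. Its $\mathcal V_{k+1}$-part and $\phi_k$ are supported in $\mathcal T_k\cap\mathcal T_{k+1}$.*

*(b) One has*
$$|\partial^pD'\tilde\chi_k|+|\partial^pD'\chi_{k+1}|\le C_p\ell_k^{-3/2-2p}h_k^{-1-C\delta},\qquad|\partial^p\phi_k|\le C_p\ell_k^{-1-2p}h_k^{-C\delta}.$$

*(c) For $t\le-2\ell_k$ one has $|\partial^p\chi_{k+1}|\le C_p\ell_k^{-C_p}e^{-cG_k}$.*

*(d) With $\psi=D'(\chi_k+\tilde\chi_k+\chi_{k+1})$, the defects*
$$e_k=\Box(\tilde\chi_k+\chi_{k+1})+\phi_kJ\beta\psi,\qquad e_k'=(\Box+m^2)\phi_k-\varsigma\langle\beta\psi,\psi\rangle$$
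*satisfy*
$$|\partial^pe_k|+|\partial^pe_k'|\le C_p\ell_k^{-C_p}2^{-h_k^{-3/4}}.$$
*Here the $\mathcal V_k$-part $e_k^+$ of $e_k$ is considered where $\tilde\chi_k$ is defined. The $\mathcal V_{k+1}$-part $e_k^-$ is considered on all of $\mathcal T_{k+1}$; outside $\mathcal T_k$ it equals $\Box\chi_{k+1}$.*

**Proof.** Put $u^0=0$ and $\lambda_0=2$. For $0\le j\le I_*$ let
$$u^{j+1}=\mathcal Nu^j,\qquad\lambda_{j+1}=\lambda_j-\tfrac14\big((j+1)I_*\big)^{-1/2}.$$
All $\lambda_j$ are at least 1, and each step is at least $1/(8I_*)$. With $\lambda=\lambda_j$ and $\lambda'=\lambda_{j+1}$,
$$\mathcal E_j\le\varepsilon^{4/5}+Ch^{1-C\delta}I_*^{5/4}\le\varepsilon^{4/5}+Ch^{1/16-C\delta}\le\varepsilon^{3/4}.$$
The norms decrease with $j$, and $\|\cdot\|_{\lambda,0}\le e^{j/2}\|\cdot\|_{\lambda,j}$. So Lemma 2.3 gives by induction
$$\|u^{j+1}-u^j\|_{\lambda_{j+1},j}\le\varepsilon^{3(j+1)/4},\qquad\|u^{j+1}-u^j\|_{\lambda_{j+1},0}\le2^{-j}\varepsilon^{3/4},\qquad\|u^{j+1}\|_{\lambda_{j+1},0}\le2\varepsilon^{3/4}.$$

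We take $u=u^{I_*}$. Its defect in (2.7) is $F(u^{I_*-1})-F(u^{I_*})$. By the estimates in the proof of Lemma 2.3, this has norm at most $h^{-C}2^{-I_*}$ in $\|\cdot\|_{1,0}$.

Let $a_{k+1}=a$. Let $\tilde\chi_k$ and $\phi_k$ be obtained from $Q_1r_1^{-3/2}b+\chi^3$ and $\phi$ by inserting the phases and undoing the scaling. Each derivative in the original variables costs at most $\ell^{-1}h^{-1-C\delta}\le\ell^{-2}$. This gives (b) and (d).

Part (a) follows from the support properties and Lemma 1.2(b), since $u_1$ is transported forward along the rays. For $t\le-2\ell_k$ we have $W=e^{-\gamma_\infty}$, which gives (c).

Finally, let $|\log(r_{k+1}/\ell_{k+1})|\le1$. Then $Z\ge C_1$, so $W=1$ and $P_2a^0=f_{k+1}$. If $Z'$ denotes the first component of $X_{k+1}$, then
$$Z=\nu^{-1}\log\frac{1+\nu^{-1}e^{\varepsilon\nu Z'}}2 ,$$
and this change of variables satisfies the hypothesis of (G3). Since $\sigma'_{k+1}/\sigma_k=o(1)$, we obtain in the variables $X_{k+1}$
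$$|\partial_\theta a_{k+1}|_{\sigma'_{k+1}}\le CG_k,\qquad|\partial_\theta(P_{k+1}a_{k+1}-f_{k+1})|_{\sigma'_{k+1}}\le C\varepsilon_k^{3/4}.$$
Hence $a_{k+1}$ is admissible. ∎

## 3 Blow-up

We start from $a_0=f_0$, with $U_0$ given by Lemma 1.1, and apply Proposition 2.1 for all $k\ge0$. Let $t_k=-2\ell_k$. We work on $[t_1,0)\times\mathbf R^4$, where beam 0 is no longer present. Put
$$\mathcal K=\{(t,x):t_1\le t<0,\ |x|\le-t\}.$$

Let $\zeta_k(t)$ be a smooth cut-off at scale $\ell_{k+1}$. It equals 1 for $t\le-\ell_k+C_0\ell_{k+1}$ and vanishes for $t\ge-\ell_k+2C_0\ell_{k+1}$. Define
$$\psi^{\rm a}=\sum_{k\ge1}\zeta_kD'(\chi_k+\tilde\chi_k),\qquad\phi^{\rm a}=\sum_{k\ge1}\phi_k,$$
$$F=\sum_{k\ge0}(\zeta_ke_k^++\zeta_{k+1}e_k^-),\qquad F'=\sum_{k\ge1}e_k' .$$
Since $e^{-cG_k}$ decays faster than every power of $\ell_k$, Proposition 2.1(c), (d) show that these series converge in $C^\infty$. All terms are supported in $|x|\le1$.

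By Lemma 1.2(c), the cut-offs have no effect in $\mathcal K$. By Lemma 1.2(a) and Proposition 2.1(a), both chiralities are present only in the sets $\mathcal T_k\cap\mathcal T_{k+1}$. In such a set only $\chi_k,\tilde\chi_k,\chi_{k+1},\phi_k$ contribute. Therefore
$$D\psi^{\rm a}+\phi^{\rm a}J\beta\psi^{\rm a}=F,\qquad(\Box+m^2)\phi^{\rm a}-\varsigma\langle\beta\psi^{\rm a},\psi^{\rm a}\rangle=F'\qquad\text{in }\mathcal K. \tag{3.1}$$

On $[t_k,t_{k+1}]$ the beams with number at most $k-1$ have ended. Those with number at least $k+2$ are still covered by Proposition 2.1(c). With $A_k=\ell_k^{-1}h_k^{-0.7}$ and $\delta$ small, we therefore have on this interval
$$|\partial^p\psi^{\rm a}|\le C_p\ell_k^{-2p}A_k^{3/2},\qquad|\partial^p\phi^{\rm a}|\le C_p\ell_k^{-2p}A_k. \tag{3.2}$$
Only the defects with index at least $k-1$ occur there, so
$$\|F\|_{H^p}+\|F'\|_{H^p}\le C_p\exp(-h_k^{-0.74}). \tag{3.3}$$

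**Lemma 3.1.** *The system*
$$\begin{aligned}
Dv&=-J\beta(\phi^{\rm a}v+w\psi^{\rm a}+wv)-F,\\
(\Box+m^2)w&=\varsigma\big(2\langle\beta\psi^{\rm a},v\rangle+\langle\beta v,v\rangle\big)-F'
\end{aligned} \tag{3.4}$$
*has a smooth solution on $[t_1,0)\times\mathbf R^4$. For all $k\ge1$ and $p\ge3$ it satisfies*
$$y_k:=\sup_{[t_k,t_{k+1}]}\big(\|v\|_{H^p}+\|w\|_{H^{p+1}}+\|w_t\|_{H^p}\big)\le C_p\exp(-h_k^{-0.73}).$$

**Proof.** For $n\ge2$ we solve (3.4) backwards in time, with zero data at $t_n$. On $[t_k,t_{k+1}]$ we use
$$\|f\|=\sum_{l\le p}\ell_k^{2l}\|\nabla^lf\|_{L^2},\qquad\mathcal Y=\|v\|+A_k^{1/2}\|w\|+A_k^{-1/2}\|\partial_{t,x}w\| .$$
By (3.2), multiplication by $\psi^{\rm a}$ has norm at most $C_pA_k^{3/2}$, and multiplication by $\phi^{\rm a}$ at most $C_pA_k$.

Suppose $|v|+|w|\le1$. The energy inequalities for $D$ and $\Box$, together with the tame product estimate, give
$$\mathcal Y(t)\le C\mathcal Y(t_{k+1})+C_p\int_t^{t_{k+1}}\big(A_k\mathcal Y+\|F\|+\|F'\|\big)\,dt' .$$
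The interval has length at most $2\ell_k$. We apply Gronwall's lemma and (3.3), and absorb powers of $\ell_k$ into the exponential. This yields
$$y_k\le\exp(C_ph_k^{-0.7})\big(y_{k+1}+\exp(-h_k^{-0.74})\big),\qquad y_n:=0 .$$
Since $\sum_{l\le j}h_l^{-0.7}\le2h_j^{-0.7}$, iteration gives
$$y_k\le\sum_{j\ge k}\exp\big(2C_ph_j^{-0.7}-h_j^{-0.74}\big)\le C_p'\exp(-h_k^{-0.73}),$$
with $C_p'$ independent of $n$ and $\ell_0$.

For $p=3$ and small $\ell_0$ this implies $|v|+|w|\le\frac12$. By continuity the solution exists on $[t_1,t_n]$ and obeys the bounds for every $p$. As $n\to\infty$, a subsequence converges in $C^\infty_{\rm loc}$ to the required solution. ∎

**Theorem 3.1.** *Let $d\ge4$ and $g\neq0$, and assume (A1) and (A2). For every $\epsilon>0$ there are $T\in(0,\epsilon)$ and data $\psi_0,\phi_0,\phi_1\in C_0^\infty(\mathbf R^d)$ with $\|\psi_0\|_{L^2}<\epsilon$ such that (0.1), (0.2), (0.3) has no smooth solution on $[0,T]\times\mathbf R^d$.*

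*More precisely, the data determine a smooth solution in the cone $\{0\le t<T,\ |x|\le T-t\}$, and*
$$\limsup_{t\to T}\ (T-t)^{7/4}\sup_{|x|\le T-t}|\psi(t,x)|>0 .$$

**Proof.** By (3.1) and (3.4), the pair $\psi=\psi^{\rm a}+v$, $\phi=\phi^{\rm a}+w$ solves (1.1) in $\mathcal K$.

Consider the two points with $r_k=2\ell_k$, $y_k=0$ and $\omega_ks_k\in\{0,\pi/2\}$. There $t=-2\ell_k(1+o(1))$ and $x=-\ell_k(n_k+n_{k+1})+o(\ell_k)$. So for $k\ge2$ both points lie in $\mathcal K$. By Lemma 1.2 and Proposition 2.1(a), only $\chi_k$ contributes to $\psi^{\rm a}$ at these points. Admissibility gives
$$\psi^{\rm a}=-2^{-1/2}q_k\omega_k\big(\operatorname{Im}(\xi_ke^{i\omega_ks_k})+o(1)\big).$$
Since $|\xi_k|=1$ and $|v|\le\frac12$, at one of the two points we have
$$|\psi|\ge c\,q_k\omega_k\ge c\,\ell_k^{-7/4}.$$

At time $t_1$ the first beam is bounded by $Cq_1\omega_1G_1^2$ and is supported in a ball of radius $C\ell_2$. Its charge is therefore at most
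$$CG_1^5\,\omega_1\omega_2\ell_2^3\le CG_1^5\,\ell_1^{1/2}=o(1).$$
The other beams and $v$ are $o(1)$ in $L^2$, by Proposition 2.1(c) and Lemma 3.1.

Now undo the substitutions leading to (1.1), extend the solution as a constant in $x_5,\dots,x_d$, and shift time by $T=2\ell_1$. Multiply the data by a fixed function in $C_0^\infty(\mathbf R^d)$ which equals 1 on the unit ball. For small $\ell_0$ we have $T<\epsilon$ and $\|\psi_0\|_{L^2}<\epsilon$.

By finite speed of propagation, any smooth solution with these data agrees in the cone with the one we have constructed. That solution is unbounded at the vertex, at the stated rate. ∎

**Remark.** The exponent $7/4$ exceeds the self-similar exponent $3/2$. In dimension $d$ a beam needs charge of order $G_k\omega_k\omega_{k+1}\ell_{k+1}^{d-1}$ to amplify the next one, while geometric optics requires $\omega_k\ell_{k+1}\to\infty$. These requirements are compatible with finite charge only for $d>3$. Assumptions (A1) and (A2) provide the symmetry $(\psi,\phi)\mapsto(\Gamma\psi,-\phi)$ of (1.1), on which the parity rule rests.
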